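# The exact power of the Kolmogorov-random strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the set of Kolmogorov-random strings. For every optimal machine, we prove that PSPACE reduces to $R$ deterministically and nonadaptively in polynomial time, and that $\mathrm{EXPSPACE}\subseteq \mathrm P^R=\mathrm{NP}^R=\mathrm{PSPACE}^R$. For prefix complexity, these inclusions match the upper bounds of Allender, Friedman and Gasarch, so the machine-independent power of $R$ is exactly PSPACE nonadaptively and exactly EXPSPACE adaptively. For plain complexity we also determine the adaptive class exactly. It contains every decidable language and some undecidable ones, which refutes a conjecture of the same authors. As a consequence, we characterize the statements that have polynomial-size proofs from true facts about Kolmogorov complexity.

## 1. Introduction

Bienvenu, Romashchenko, Shen, Taveneaux and Vermeeren [7] asked what can be derived from information about Kolmogorov complexity. They showed that complete information proves all true $\Pi_1$ sentences if proof length is ignored. They also showed that randomly chosen axioms give polynomial-size proofs of true quantified Boolean formulas. We determine what can be derived *feasibly* from knowing which strings are random. In its computational form, this problem goes back to [2, 3].

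A plain or prefix-free machine $U$ is *optimal* if its complexity function is minimal, up to an additive constant, among machines of its kind. Put
$$R_U=\{z: z\text{ has no }U\text{-description shorter than }|z|\}.$$
Write $\mathrm P_{tt}^R$ for deterministic polynomial time with nonadaptive queries to $R$. To remove artifacts of the machine, one intersects over all optimal $U$.

### Previous results

For every $U$, with $R=R_U$, it was known that $\mathrm{BPP}\subseteq\mathrm P^R_{tt}$ [9], $\mathrm{PSPACE}\subseteq\mathrm P^R$ [3] and $\mathrm{NEXP}\subseteq\mathrm{NP}^R$ [2]. Hirahara [13] improved the last two inclusions to $\mathrm{EXP^{NP}}\subseteq \mathrm P^R$.

Allender, Friedman and Gasarch [4] proved upper bounds for decidable languages. Cai, Downey, Epstein, Lempp and Miller [11] removed the decidability assumption. With $U$ ranging over prefix-free machines, these results give
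$$\mathrm{BPP}\subseteq\bigcap_U\mathrm P^{R_U}_{tt}\subseteq\mathrm{PSPACE},\qquad
\mathrm{EXP^{NP}}\subseteq\bigcap_U\mathrm P^{R_U}\subseteq\bigcap_U\mathrm{NP}^{R_U}\subseteq\mathrm{EXPSPACE}.\tag{1}$$
Allender [1] conjectured that the first and last intersections are BPP and NEXP. Hirahara [12, 13] showed that these conjectures would imply unlikely collapses, but the classes remained unidentified.

For plain complexity, the authors of [4] conjectured the same upper bounds for decidable languages. Milovanov showed that the halting problem lies in $\mathrm P^{R_U}$ for some plain $U$ [15], but not for all [16]. Whether the intersection contains an undecidable language remained open.

### New results

Let $\mathrm{EXPSPACE}^{R[\mathrm{poly}]}$ denote space $2^{\mathrm{poly}(n)}$ with oracle queries of polynomial length. Define $\mathrm{EXP}^{R[\mathrm{poly}]}$ similarly. Queries in $\mathrm{PSPACE}^R$ also have polynomial length.

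**Theorem A.** For every optimal plain or prefix-free $U$, $\ \mathrm{PSPACE}\subseteq\mathrm P_{tt}^{R_U}$.

**Theorem B.** For every optimal plain or prefix-free $U$, with $R=R_U$,
$$\mathrm P^{R}=\mathrm{NP}^{R}=\mathrm{PSPACE}^{R}=\mathrm{EXPSPACE}^{R[\mathrm{poly}]}\supseteq\mathrm{EXPSPACE}.$$

These theorems close both gaps in (1).

**Corollary.** With $U$ ranging over optimal prefix-free machines,
$$\bigcap_U\mathrm P^{R_U}_{tt}=\mathrm{PSPACE},\qquad \bigcap_U\mathrm P^{R_U}=\bigcap_U\mathrm{NP}^{R_U}=\mathrm{EXPSPACE}.$$

The answer for plain complexity is different. Let $\mathcal D$ be the class of languages $L$ with a computable approximation $L_{n,s}\subseteq\{0,1\}^n$ that converges to $L\cap\{0,1\}^n$ and satisfies
$$|\{s:L_{n,s+1}\ne L_{n,s}\}|\le\mathrm{poly}(n).$$
This class contains all decidable languages. It also contains all sparse computably enumerable (c.e.) languages, including the unary halting problem.

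**Theorem C.** With $U$ ranging over optimal plain machines, $\ \bigcap_U\mathrm P^{R_U}=\mathcal D$.

The reductions and their polynomial time bounds may depend on $U$, as the definitions of these classes allow. Section 8 gives the consequences for proof length.

### The main idea

We can write messages into $R$ by compressing strings. However, the machine $U$ can compress a constant factor more than we can, so it can forge any message. We therefore design a game in which the correct side wins while spending an arbitrarily small fraction of the total expenditure, even when its moves can be forged. We play this game inside $R$, and the reduction reads the final position.

## 2. Preliminaries

Fix $U$. Let $R=R_U$, and let $E$ be its complement. Enumerate $E$ one string at a time, writing $E_s$ for the set at stage $s$, with $E_0=\emptyset$. Put $N_\ell=|E\cap\{0,1\}^\ell|$ and $\mu_\ell=N_\ell/2^\ell$. In the prefix-free case, Kraft's inequality gives $\sum_\ell\mu_\ell\le 1/2$.

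There is a rational $\delta>0$ such that $\mu_\ell\le1-\delta$ for all $\ell$. To see this in the plain case, note that there are only $2^\ell-1$ descriptions shorter than $\ell$. For a suitable constant $c$ and all $\ell>2c$, at least $2^{\ell-c}$ of them describe strings $ww$ with $|w|=\ell-c$. Fix such a $\delta$.

**Lemma 1 (writing).** Let $Y_1,Y_2,\dots$ be uniformly c.e. sets, and let $y_{t,\ell}$ be the density of $Y_t$ in $\{0,1\}^\ell$. Assume $\sum_\ell y_{t,\ell}\le4^{-t}$ if $U$ is prefix-free, and $\sup_\ell y_{t,\ell}\le4^{-t}$ if $U$ is plain. Then $Y_t\subseteq E$ for all large $t$.

*Proof.* In the prefix-free case, $\sum_t\sum_{z\in Y_t}2^{t-|z|}\le1$. By the Kraft–Chaitin theorem, every $z\in Y_t$ has complexity at most $|z|-t+O(1)$.

In the plain case, describe $z\in Y_t$ by a self-delimiting code for $t$, followed by its index among the strings of its length in $Y_t$, written with exactly $|z|-2t$ bits. This gives complexity at most $|z|-2t+O(\log (t+1))$. ∎

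**Lemma 2 (footprints).** Let $4/\delta\le H\le\Lambda$, where $H,\Lambda$ are powers of two, and let $2^q\ge\Lambda^7$. To each nonempty word of length at most $\Lambda$ over a four-letter alphabet one can assign, in time $\mathrm{poly}(2^q)$, a subset of $\{0,1\}^q$ of density $1/H$, called its *footprint*, with the following property. A set of density $\mu\le1-\delta/2$ contains the footprints of at most $4H\mu/\delta$ words.

*Proof.* Let $F$ be the field with $\Lambda^3$ elements. Represent the letters by distinct nonzero elements, so that distinct words $w$ give distinct polynomials $P_w$ of degree less than $\Lambda$. Fix a surjective $\mathbb F_2$-linear map $\lambda:F\to\{0,1\}^{\log H}$. The footprint of $w$ consists of the strings that begin with a triple
$$(\alpha,\ \beta,\ \lambda(\beta P_w(\alpha))),\qquad \alpha,\beta\in F.$$
The footprints of two distinct words intersect in density at most $H^{-1}(\Lambda^{-2}+H^{-1})\le H^{-2}(1+1/H)$.

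Suppose $N\geq1$ footprints lie in a set of density $\mu$. Cauchy–Schwarz, applied to the sum of their indicator functions, gives
$$(N/H)^2\le\mu\bigl(N/H+(N/H)^2(1+1/H)\bigr).$$
Since $1-\mu(1+1/H)\ge\delta/4$, we obtain $N\le 4H\mu/\delta$. ∎

We also use the dispersers of Ta-Shma, Umans and Zuckerman [19], in the form stated in [20]. For constant $\varepsilon>0$ and all $K\le2^n$, there is a polynomial-time explicit bipartite graph with left side $\{0,1\}^n$, left degree $\mathrm{poly}(n)$, and right side $\{0,1\}^{m'}$, where $2^{m'}=\Omega(K/n^3)$. In this graph, any $K$ left vertices together have at least $(1-\varepsilon)2^{m'}$ neighbors.

Take $\varepsilon=\delta/8$ and $K=\Theta(2^mn^3)$, and truncate right vertices to $m$ bits. This gives the following statement, which is trivial when $K>2^n$.

**Fact 3.** There is an integer $c$ such that, for all $n\ge2$ and $0\le m\le n$, each $x\in\{0,1\}^n$ has a nonempty, polynomial-time computable set of at most $n^c$ *neighbors* in $\{0,1\}^m$ with this property. For every set $A\subseteq\{0,1\}^m$ of density at least $\delta/4$, at most $2^mn^c$ strings $x$ have no neighbor in $A$.

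## 3. Playing games inside the random strings

A *tree* is a finite, nonempty, prefix-closed set of words over $\{0,1,\#\}$.

A *strategy* assigns a tree $\Gamma(k,x,T)$ to every integer $k\ge1$, binary string $x$ and tree $T$, subject to two conditions. First, the relation $u\in\Gamma(k,x,T)$ is c.e. Second, there is a computable integer function $b$ such that every chain of trees $T_0\subseteq\dots\subseteq T_s$ satisfies
$$\Bigl|\bigcup_{i\le s}\Gamma(k,x,T_i)\Bigr|\le\frac{|T_s|}{k}+(|x|+2)^{b(k)}.\tag{2}$$
Think of $T$ as everything written so far, by anyone, and of $\Gamma(k,x,T)$ as our response.

**Theorem 4 (closure).** For every strategy $\Gamma$, there are an integer $k$ and a polynomial-time algorithm with nonadaptive queries to $R$ that, on input $x$, outputs a tree $T$ with $\Gamma(k,x,T)\subseteq T$.

*Proof.* We enumerate sets $Y_t$, uniformly in $t$, and then apply Lemma 1.

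**Parameters.** Put $k=\lceil24\cdot4^t/\delta\rceil$, and let $a$ be the least odd integer with $a\ge2c+b(k)+6$. A *scale* is a number $n=2^{2^j}\ge n_0$. At scale $n$, put
$$g=\log n,\qquad B=n^{b(k)},\qquad H=n^a,\qquad\Lambda=H^2.$$
Choose $n_0$, computably from $t$, so that all scales satisfy
$$n\ge12k4^t,\qquad 15ag\le n,\qquad n+kB+4H/\delta\le\Lambda.$$
The *inputs* at scale $n$ are the strings $x$ with $|x|+2\le n$. We pad them injectively to $n$ bits when using Fact 3.

**Boards.** The *layers* at scale $n$ are $m=n,n-2g,\dots,2g,0$. For each $p\in\{0,1\}^m$, layer $m$ has a *board* $p\{0,1\}^{15ag}$. The length $\ell=m+15ag$ is an odd multiple of $g=2^j$, so it determines the scale and the layer. Hence all boards are disjoint.

A board is *saturated* at stage $s$ if $E_s$ has density greater than $1-\delta/2$ in it. Since $\mu_\ell\le1-\delta$, at least a $\delta/2$ fraction of the boards in each layer are never saturated.

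A *record* is a nonempty word of length at most $\Lambda$ over $\{0,1,\#,*\}$. Lemma 2 gives it a footprint on each board of scale $n$. A record is *present* on a board at stage $s$ if its footprint lies in $E_s$. To *write* a record is to enumerate its footprint into $Y_t$.

The *tickets* of an input $x$ are the records $x{*}^i$ for $1\le i\le kB$. We say that $x$ is *admitted* on a board if all its tickets are present there. In that case its tree on that board is
$$\{u\in\{0,1,\#\}^*: x{*}u'\text{ is present for every prefix }u'\text{ of }u\}.$$

**Assigning homes.** We use greedy online matching, as in [6, 20]. A board is *full* once it has been the home of $Q=n^{2c+3}$ inputs.

Each input starts at layer $n$, without a home. At stage $s$, process the inputs at scales $n\le s$ one at a time. If an input has no home, or its home is saturated, it moves to a neighbor in its current layer that is neither saturated nor full. If there is none, it descends one layer and tries again.

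We claim that at most $2^mn^{c+2}$ inputs ever reach layer $m$. This is clear for $m=n$. Suppose it holds for $m$. Each input has at most $n^c$ homes in that layer, so at most a $1/n\le\delta/4$ fraction of the boards become full. Thus at least a $\delta/4$ fraction are never full or saturated. An input that descends has no neighbor among these boards. By Fact 3, at most $2^mn^c=2^{m-2g}n^{c+2}$ inputs descend, proving the claim.

The same count shows that the single board in layer $0$ is never full or saturated. Therefore every input eventually has a permanent home that is never saturated.

**Writing rules.**

1. When $x$ takes a home, write its tickets there.
2. Whenever $x$ is admitted on any unsaturated board, with current tree $T$, write $x{*}u$ on that board for every $u\in\Gamma(k,x,T)$, as these words are enumerated.

In rule 2, Lemma 2 gives $|T|\le4H/\delta$. By (2) and the choice of $n_0$, all written words have length at most $\Lambda$.

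**Cost.** Fix a board in which $E$ has density $\mu$. Let $N$ be the largest number of records present while the board is unsaturated. Then $N\le4H\mu/\delta$. During that period, at most $N/(kB)$ inputs are admitted, and their trees have total size at most $N$.

By (2), rule 2 writes at most $2N/k$ records on this board. Rule 1 writes at most $QkB$. The density of $Y_t$ in the board is therefore at most
$$\frac{8\mu}{\delta k}+\frac{k}{n^3}\le\frac{4^{-t}}3\,(\mu+\ell^{-2}),$$
where we used $\ell\le2n$. Averaging over the layer gives $y_{t,\ell}\le4^{-t}(\mu_\ell+\ell^{-2})/3$. This bound holds for every $t$, whether or not $Y_t\subseteq E$. So Lemma 1 applies for both kinds of machine. Fix $t$ with $Y_t\subseteq E$.

**The algorithm.** Given $x$, take the least scale $n\ge|x|+2$. Then $n=O((|x|+2)^2)$. Query all strings in all neighboring boards of $x$, in all layers. These are polynomially many nonadaptive queries.

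Find a board that, with respect to the final set $E$, is unsaturated and admits $x$. The permanent home of $x$ is one such board. Output the tree $T$ of $x$ on the board found. It has at most $4H/\delta$ nodes, so a search from the root finds it in polynomial time.

At some stage, rule 2 was applied to this final tree. Since $Y_t\subseteq E$, all records written by that application are present. Since $\Gamma(k,x,T)$ is prefix-closed, it is contained in $T$. ∎

## 4. Proof of Theorem A

It suffices to decide quantified Boolean formulas. A prenex formula $x$ with $d\le|x|$ variables defines the usual two-player game, whose positions are the words in $\{0,1\}^{\le d}$. Compute the winner and a winning strategy $\sigma$ by exhaustive search. This is allowed because $\Gamma$ has no time bound. On malformed inputs, let $\Gamma$ contain only the empty word.

Put $h=4k$. For a tree $T$ and a binary word $v$, define:

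- the *weight* $W(v)$, the number of words of $T$ that have $v$ as a prefix;
- the *stake* $S(v)$, the number of $j\ge1$ with $v\#^j\in T$.

Write $v'$ for the sibling of a nonempty position $v$. Call $v$ *funded* if $S(v)>W(v')/h$. Call a position *live* if all its nonempty prefixes are funded. Live positions belong to $T$.

Consider each live position that is consistent with $\sigma$ and at which the winner is to move. Let $v$ be the child chosen by $\sigma$, and form the word
$$v\,\#^{\,1+\lfloor W(v')/h\rfloor}.$$
Let $\Gamma(k,x,T)$ consist of the empty word and all prefixes of these words.

**Lemma 5.** $\Gamma$ is a strategy.

*Proof.* Fix $T_0\subseteq\dots\subseteq T_s$, and write $W_i,S_i$ for weights and stakes in $T_i$. Let $A$ be the set of positions that are consistent with $\sigma$ and live in some $T_i$. It is prefix-closed.

The union in (2) contains at most $2|A|$ binary words. For each chosen child $v$, it also contains at most $1+W_s(v')/h$ words $v\#^j$ with $j\geq1$. Each such $v'$ is a first deviation from $\sigma$, so these words $v'$ are pairwise incomparable. The union therefore has size at most
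$$3|A|+|T_s|/h.\tag{3}$$

It remains to bound $|A|$. For $v\in A$, let $\tau(v)$ be the last index at which $v$ is live. If $u\in A$ is a child of $v$, then $\tau(u)\le\tau(v)$. When two siblings both lie in $A$, call the one with smaller $\tau$ *early*, breaking ties arbitrarily. Let $e(v)$ count the early prefixes of $v$, and put
$$G(v)=\sum_{u\in A,\ u\text{ extends }v}(1+1/h)^{e(u)-e(v)},$$
where the sum includes $u=v$. We prove, from the leaves of $A$ upward, that
$$W_{\tau(v)}(v)\ge S_{\tau(v)}(v)+G(v).\tag{4}$$

At index $\tau(v)$ we have $W(v)\ge S(v)+1+W(v0)+W(v1)$. Since weights never decrease, this proves (4) when $v$ has at most one child in $A$.

Otherwise, let the children be $u$ and $u'$, with $u'$ early. At index $\tau(u)\ge\tau(u')$, the position $u$ is funded. Hence
$$W_{\tau(u)}(u)\ge G(u)+W_{\tau(u)}(u')/h\ge G(u)+G(u')/h.$$
Also $W_{\tau(v)}(u')\ge G(u')$. Since $G(v)=1+G(u)+(1+1/h)G(u')$, inequality (4) follows.

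At the root, (4) gives
$$\sum_{v\in A}(1+1/h)^{e(v)}\le|T_s|.$$
Because $(1+1/h)^{h^2}\ge2^h\ge h$, at most $|T_s|/h$ members of $A$ have $e(v)\ge h^2$.

Each position has at most one non-early child in $A$. Thus a member of $A$ is determined by its length and the lengths of its early prefixes. Consequently, at most $(d+1)^{h^2}$ members have $e(v)<h^2$.

So (3) is at most $4|T_s|/h+3(d+1)^{h^2}$. This proves (2) with $b(k)=16k^2+2$. ∎

Apply Theorem 4 to obtain a tree $T\supseteq\Gamma(k,x,T)$. Consider the formula game restricted to live positions, where a player with no funded move loses. Since $T$ has polynomial size, backward induction solves this game in polynomial time.

The true winner also wins the restricted game. Indeed, the inclusion $\Gamma(k,x,T)\subseteq T$ guarantees that, while he follows $\sigma$, his next move is always funded. The winner of the restricted game therefore gives the truth value of $x$. ∎

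## 5. Proof of Theorem B

**Lemma 6 (constant-size lists).** Let $\varphi$ be partial computable, with $|\varphi(x)|\le\mathrm{poly}(|x|)$. There are a constant $k$ and a polynomial-time $R$-oracle algorithm that outputs at most $k$ strings, including $\varphi(x)$ whenever it is defined.

*Proof.* Let $\Gamma(k,x,T)$ contain the empty word and, if $\varphi(x)$ is defined, all prefixes of $\varphi(x)\#^{1+\lfloor|T|/k\rfloor}$. This is a strategy. Obtain $T$ from Theorem 4, and list all binary words whose stake exceeds $|T|/k$. ∎

The next lemma uses the pruning idea of enumerative counting [10].

**Lemma 7.** Suppose an input $w$ determines polynomial-length values at the nodes of a complete binary tree of polynomial depth. Suppose that, given $w$, the following tasks take polynomial time with oracle $R$:

1. computing the value of a leaf;
2. computing the value of a node from the values of its children;
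3. given any tuple of nodes, listing at most $M$ candidates for their tuple of values, including the correct one.

Here $M\le\mathrm{poly}(|w|)$ must not depend on the tuple. Then the value of the root is computable in polynomial time with oracle $R$.

*Proof.* Let $X_0$ contain only the root. Given a set $X_i$ of nodes at depth $i$, list the candidates for the tuple of all their children. For each pair of distinct candidates, choose a child on which they differ. Let $X_{i+1}$ be the set of chosen children, so $|X_{i+1}|\le M^2$.

At the last level, compute the values directly. The correct values on $X_{i+1}$ identify the correct candidate, which gives the correct values on $X_i$. Work back to the root. ∎

### Step 1: $N_\ell$ is computable from $1^\ell$ in polynomial time with oracle $R$

Let $s_\ell$ be the first stage at which all $N_\ell$ nonrandom strings of length $\ell$ have appeared. Let $D_\ell$ count the strings of length $\ell+1$ that appear later. We first show that $D_\ell\le\mathrm{poly}(\ell)$, using a standard busy-beaver argument (compare [7, §3.1] and [16]).

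Suppose $D_\ell\ge2^d$. Wait until $2^d\lfloor N_{\ell+1}/2^d\rfloor$ strings of length $\ell+1$ have appeared. This happens after stage $s_\ell$, so the first string of length $\ell$ not yet enumerated is random. That string is described by $\ell$, $d$ and $\lfloor N_{\ell+1}/2^d\rfloor$, using $\ell-d+O(\log(\ell+2))$ bits. Hence $d=O(\log(\ell+2))$.

Now suppose $N_\ell$ is known. Give each $v\in\{0,1\}^{\le\ell+1}$ the value "number of strings in $E\cap\{0,1\}^{\ell+1}$ extending $v$". The first two conditions of Lemma 7 are immediate.

One partial computable function produces the values of any tuple of nodes from that tuple, $1^\ell$, $N_\ell$ and $D_\ell$. Apply Lemma 6 for each of the polynomially many possible values of $D_\ell$, and take the union of the lists. This gives the third condition. Lemma 7 now computes $N_{\ell+1}$. Iterate from $N_0=0$.

### Step 2: $\mathrm{PSPACE}^R\subseteq\mathrm P^R$

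The equality of polynomial space and alternating polynomial time relativizes. Thus membership of $x$ in a $\mathrm{PSPACE}^R$ language is the root value of an AND/OR tree of polynomial depth, with leaves computable in $\mathrm P^R$.

Let $m=\mathrm{poly}(|x|)$ bound the query lengths at the leaves. The numbers $N_0,\dots,N_m$ computably determine $R$ up to length $m$, and hence, together with $x$, all node values. Obtain these numbers by Step 1, then apply Lemmas 6 and 7.

### Step 3: $\mathrm{EXP}^{R[\mathrm{poly}]}\subseteq\mathrm{PSPACE}^R$

We combine an advice argument from bounded-query complexity (compare [5]) with Meyer's idea of checking a succinct computation tableau.

The Cook–Levin construction turns the computation on $x$ into an exponential-size circuit of fan-in two. Its inputs are the bits of $R$ up to a polynomial length $m$. Gates have polynomial-length names, and the wiring is computable in polynomial space. Let $V(g)$ be the value of gate $g$.

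These values are computable from $x,N_0,\dots,N_m$. By Step 1 and Lemma 6, there is a constant $k$ such that, for every tuple of gates, we can compute a list of at most $k$ vectors containing its true value vector. We use these lists for $k$-tuples.

For $i\le k$, call a vector in $\{0,1\}^i$ *persistent* for $(g_1,\dots,g_i)$ if, for all $g_{i+1},\dots,g_k$, it is a prefix of some vector listed for $(g_1,\dots,g_k)$. Persistence is decidable in $\mathrm{PSPACE}^R$, and the true vector is always persistent.

Call $(g_1,\dots,g_i)$ *ambiguous* if, for every $j\le i$, the vector
$$(V(g_1),\dots,V(g_{j-1}),1-V(g_j))$$
is persistent for $(g_1,\dots,g_j)$. The empty tuple is ambiguous. No $k$-tuple is ambiguous, since its list would contain the true vector and $k$ other vectors.

Take a longest ambiguous tuple $(g_1,\dots,g_i)$, and let $a_j=V(g_j)$. By maximality, every gate $g$ satisfies
$$V(g)=1\iff(a_1,\dots,a_i,1)\text{ is persistent for }(g_1,\dots,g_i,g).\tag{5}$$

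A $\mathrm{PSPACE}^R$ machine tries all $i<k$, all $g_1,\dots,g_i$ and all $a_1,\dots,a_i$. For each choice it defines gate values by (5), and checks every input and gate of the circuit. Some choice passes. Any choice that passes gives the true values, including the output.

### Step 4: $\mathrm{EXPSPACE}^{R[\mathrm{poly}]}\subseteq\mathrm{EXP}^{R[\mathrm{poly}]}$

Given $x$, form a string $y$ consisting of $x$, the table of $R$ up to the query bound $m$, and padding as long as the space bound. Acceptance is a PSPACE property of $y$. Apply the reduction of Theorem A to $y$. This takes time $2^{\mathrm{poly}(|x|)}$.

That reduction is nonadaptive, so its $i$-th query is computable from $x,N_0,\dots,N_m$ and $i$. Every query therefore has complexity at most $q(|x|)$, for a fixed polynomial $q$. Queries longer than $q(|x|)$ are nonrandom and can be answered without the oracle.

Steps 2–4 give $\mathrm{EXPSPACE}^{R[\mathrm{poly}]}\subseteq\mathrm P^R$. The remaining inclusions in Theorem B are immediate. ∎

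## 6. Plain complexity: the lower bound

In this section $U$ is plain, so Lemma 1 provides a separate writing budget at each length. As in Kummer's proof of truth-table completeness [14], we exploit the fact that a forgery increases the density of $E$. The new ingredient is a chain of blocks, each recording where the next block should be read.

**Lemma 8.** For every c.e. set $W\subseteq\mathbb N$, the language $\{1^n:n\in W\}$ lies in $\mathrm P^R$.

*Proof.* We enumerate $Y_t$ uniformly in $t$. Put $A=4^t$, and choose $j_0$ so that $2A(j+1)\le2^{j-1}$ for all $j\ge j_0$.

For $j\ge j_0$, let $\Sigma_j=\{0,\dots,2^j-1\}$. *Block $j$* consists of the lengths in $[2^{jA},2^{jA+1})$, addressed in order by the words in $\Sigma_j^A$. A word $\kappa\in\Sigma_j^{\le A}$ is *lit* if $E_s$ has density at least $|\kappa|/A$ at every length whose address extends $\kappa$. No word of length $A$ is ever lit, because every length has a random string.

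Block $j$ has a lit *pointer* $\kappa_j$, initially empty, which only grows by appending letters. It also has a growing *message* $S_j\subseteq\Sigma_j$, with two parts:

- the elements of $W\cap[0,2^{j-1})$ enumerated so far;
- the numbers $2^{j-1}+2i+w_i$, where $w_0w_1\cdots$ is $\kappa_{j+1}$ written with $j+1$ bits per letter.

At stage $s$, process $j=s,s-1,\dots,j_0$. Update $S_j$, and then act as follows.

1. If $\kappa_jf$ is lit for some $f\in\Sigma_j\setminus S_j$, replace $\kappa_j$ by $\kappa_jf$ for the least such $f$.
2. Otherwise, *mark* every word $\kappa_jf$ with $f\in S_j$ that has not yet been marked. To mark a word, take each length $\ell$ whose address extends it, and put $2^\ell/A$ strings of length $\ell$ outside $E_s$ into $Y_t$. If fewer remain, take them all.

Messages only grow, so the pointer never moves to a marked word. The marked words in a block are therefore pairwise incomparable. Each length is used at most once, and Lemma 1 applies.

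Fix $t$ with $Y_t\subseteq E$. The case "fewer remain" cannot occur, since it would leave no random string of that length. Hence every marked word becomes lit.

Each pointer and each message stabilizes. By the two rules, their final values satisfy
$$f\in S_j\iff\kappa_jf\text{ is lit with respect to }E.$$
Thus the final $\kappa_j$ and the numbers $N_\ell$ in block $j$ determine both $W\cap[0,2^{j-1})$ and the final $\kappa_{j+1}$.

Hardwire the final $\kappa_{j_0}$, and decode successive blocks until $2^{j-1}>n$. All lengths involved are polynomial in $n$, and Step 1 of Section 5 supplies the numbers $N_\ell$. ∎

**Proof that $\mathcal D\subseteq\mathrm P^R$.** Let $L\in\mathcal D$. Write the successive approximations at length $n$ as $2^n$-bit words $w_{n,1},\dots,w_{n,q(n)}$, where $q(n)\le\mathrm{poly}(n)$.

For $t$ with $4^t\ge4/\delta$, use Lemma 2 with $H=4^t$ and $\Lambda=2^{n+2t}$. When $w_{n,i}$ appears, put into $Y_t$ its footprint at length
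$$\ell(n,i)=7\bigl((n+i)^2+n+2t\bigr).$$
These lengths are distinct, so Lemma 1 gives a $t$ with $Y_t\subseteq E$.

Let $F_{n,i}$ be the set of $2^n$-bit words whose footprints at length $\ell(n,i)$ lie in $E$. These sets are uniformly c.e. Each has at most $4H/\delta$ elements, and $F_{n,i}$ contains $w_{n,i}$ whenever that word exists.

The following condition on $(n,i,r)$ is c.e.: "$w_{n,i}$ exists, and at least $r$ members of $F_{n,i}$ precede it lexicographically." By Lemma 8, we can therefore find $q(n)$, and the rank of $w_{n,q(n)}$ in $F_{n,q(n)}$, in time $\mathrm{poly}(n)$ with oracle $R$.

Exhaustive search now finds $w_{n,q(n)}$ in exponential space, using queries of polynomial length. Theorem B gives $L\in\mathrm P^R$. ∎

## 7. Plain complexity: the upper bound

Suppose $L\in\mathrm P^{R_U}$ for every optimal plain $U$. We prove that $L\in\mathcal D$. Since $L$ is computable from the halting problem, it has a computable pointwise approximation $L_s$.

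We build two optimal machines and try to make reductions to their random strings disagree. The game method is Muchnik's [17], as developed in [4, 11]. Milovanov [16] also uses games with prices. Our prices come from a potential function, as in Blackwell's approachability theorem [8].

### Prices and games

Fix an optimal plain machine $V$, with complexity function $C_V$. Let $Z=\{z:C_V(z)<|z|-9\}$. We enumerate sets $Y^0,Y^1$ and put $E^i=Z\cup Y^i$.

At any moment, let $z_\ell\le2^{-9}$ be the density at length $\ell$ of the enumerated part of $Z$. Let $y_\ell$ be the sum of the current densities of $Y^0$ and $Y^1$. For $\ell\ge1$, put
$$u_\ell=y_\ell-64z_\ell,\qquad\gamma_\ell=\frac1{256\ell^2},\qquad\pi_\ell=\gamma_\ell+\max(u_\ell,0).$$
A string of length $\ell$ *costs* $\pi_\ell2^{-\ell}$.

List all pairs $(M_e^0,M_e^1)$, $e\ge0$, of clocked polynomial-time oracle machines with outputs in $\{0,1\}$. On *side* $i$, the machine $M^i_e$ uses the current $E^i$ as its oracle. Requirement $e$ has two parameters:

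- $f_e$, the largest length in the window of any attack (defined below) started so far by a requirement $e'<e$, or $1$ if there is none;
- $s_e$, the last stage at which $e$ was initialized, initially $0$.

For an input length $n$, let $m$ be the maximum of $f_e+1$ and the two time bounds. The *window* is the interval of lengths $(f_e,m]$. Put
$$\eta=2^{-e-s_e}\gamma_m^2/128.$$

Fix $x\in\{0,1\}^n$, a side $i$ and a bit $b$. Consider the following finite game, starting from the current $E^i$, with prices frozen. Whenever the output of $M_e^i(x)$ is not $b$, we must add strings from the window to make it $b$. Otherwise, the opponent may add a nonempty batch of new strings from the window.

Say that side $i$ *holds $b$ with budgets $(r',r)$* if we can always respond, at total cost at most $r'$, provided the opponent's total cost is at most $r$. For rational budgets this is decidable, and a winning strategy can be computed.

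For every $r\geq0$, each side holds some bit with budgets $(r,r)$. To see this, give two players, $0$ and $1$, budget $r$ each. Whenever the output is not $b$, player $b$ must change it to $b$ or lose. One player wins this finite game. His strategy holds his bit, if consecutive batches of the opponent are treated as one move.

An *attack at length $n$* consists of $x\in\{0,1\}^n$, a bit $b$ and $r\in\{\eta,\eta/2,\dots,\eta/2^m\}$, such that side $0$ holds $b$ and side $1$ holds $1-b$, both with budgets $(8r,r)$.

**Lemma 9.** Suppose there is no attack at length $n$. Then, on every $x\in\{0,1\}^n$, both sides currently output the same bit, and both hold it with budgets $(\eta,\eta)$.

*Proof.* Choose a bit $b_i(r)$ that side $i$ holds with budgets $(r,r)$. Since there is no attack, $b_0(r)=b_1(r)$ and $b_0(2r)=b_1(r)$ throughout the allowed range. So all these bits are equal. The smallest allowed $r$ is less than the cost of any string in the window, so for this $r$ the bit $b_i(r)$ is the current output. ∎

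### Construction

To *initialize* $e$ at stage $s$ means to set $s_e=s$ and cancel its running attack, if any. Fix a computable sequence $n_0,n_1,\dots$ containing every natural number infinitely often. Stage $s\ge1$ has two steps.

1. Enumerate the next string $z$ of $Z$. Initialize all $e$ with $f_e\ge|z|$. If $|z|$ lies in the window of a running attack, compute the total cost, at that attack's frozen prices, of the window strings entering $Z$ since it began. If the cost exceeds $r$, the attack is *completed* and stops. Otherwise, treat $z$ as an opponent's move on each side where it is new. Put the responses into $Y^0$ and $Y^1$.

2. Let $e=n_s$, and let $h$ be the number of inspections $e$ has made so far. If $e$ has no running attack, and both its machines currently agree with $L_s$ on all inputs of length at most $h$, then $e$ *inspects* length $n_h$. If an attack exists at that length, initialize all $e'>e$, start the attack, and make its opening moves. If no attack exists, the inspection is *quiet*.

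Running attacks have disjoint windows. During an attack, its window changes only through $Z$ and its own moves. Lengths at most $f_e$ change only at stages when $e$ is initialized. Hence a running attack keeps its two outputs different.

### The budget

**Lemma 10.** At all times, $y_\ell\le1/4$ and $\pi_\ell\le1$.

*Proof.* Define
$$F_\ell(u)=\gamma_\ell u+\tfrac12\max(u,0)^2,\qquad\Phi=\sum_{\ell\geq1} F_\ell(u_\ell).$$
Each $F_\ell$ is increasing, its derivative is 1-Lipschitz, and $F'_\ell(u_\ell)=\pi_\ell$. Initially $\Phi=0$. Enumerations into $Z$ outside running windows only decrease $\Phi$.

Consider one attack, with frozen prices $\pi_\ell$. Its increments $\alpha_\ell$ of $y_\ell$ satisfy $\sum\pi_\ell\alpha_\ell\le16r$. If the attack is completed, scale down the increments of $z_\ell$ in its window to numbers $\zeta_\ell$ with $\sum\pi_\ell\zeta_\ell=r$. Otherwise, put $\zeta_\ell=0$. Replacing the actual increments by $\zeta_\ell$ can only overestimate the change in $\Phi$.

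In the window, $\pi_\ell\ge\gamma_m$, and $r\le\gamma_m^2/128$. Thus $\alpha_\ell$ and $64\zeta_\ell$ are both at most $\gamma_m/2$. Within that distance of the initial $u_\ell$, the derivative of $F_\ell$ lies between $\pi_\ell/2$ and $3\pi_\ell/2$. So the change in $\Phi$ attributable to this attack is at most
$$\tfrac32\sum\pi_\ell\alpha_\ell-32\sum\pi_\ell\zeta_\ell.$$
This is negative for a completed attack, and at most $24\eta$ for any other attack.

For each pair $(e,s_e)$, at most one attack is cancelled or still running. Therefore
$$\Phi\le24\sum_{e,s\ge0}2^{-e-s}\gamma_1^2/128<1/256.$$
Since $u_\ell\ge-1/8$, we also have $\sum\gamma_\ell u_\ell>-1/256$. It follows that $\frac12\max(u_\ell,0)^2\le1/128$, so $u_\ell\le1/8$. Both claims follow. ∎

Define $U_i(0^9p)=V(p)$. Let $U_i(1q)$ be the string of length $|q|+2$ whose index in the enumeration of that length in $Y^i$ is $q$, counting from zero. Lemma 10 guarantees enough descriptions. Each $U_i$ is optimal, and its set of nonrandom strings is exactly $E^i$.

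### Extracting the approximation

By the hypothesis on $L$, there is a least $e$ such that both machines $M_e^i$ compute $L$ from the final sets $E^i$. Each $e'<e$ has a permanent disagreement with $L$, so it makes only finitely many inspections. Hence $f_e$ stabilizes, and $e$ is initialized only finitely often. Consider only the stages after its last initialization.

Every attack of $e$ is completed, since otherwise its two machines would disagree in the limit. Thus $e$ inspects every length $n$ infinitely often. Once all sets have settled up to length $m$, no further attack at length $n$ could be completed. All later inspections of $n$ are therefore quiet and display the correct outputs.

Approximate $L\cap\{0,1\}^n$ by the table of outputs at the latest quiet inspection of $n$, using the empty set before the first one. This approximation is computable and converges correctly. To count its changes, let
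$$\Psi=\sum_{1\le\ell\le m}(y_\ell+64z_\ell).$$
This quantity never decreases and is at most $m$. We claim that two quiet inspections of $n$ give the same table if $\Psi$ increases by at most $\eta/2$ between them.

Let $b$ be the output on $x$ at the first inspection. By Lemma 9, side $0$ holds $b$ with budgets $(\eta,\eta)$. The window strings added to $E^0$ between the inspections cost at most $\eta/2$ at the old prices. Treat them as the opponent's first batch. At the second inspection, side $0$ then holds $b$ with budgets $(\eta,\eta/2)$ at the old prices.

Each price in the window has changed by at most $\eta/2\le\gamma_m/2$, hence by at most a factor of two. So side $0$ holds $b$ with budgets $(2\eta,\eta/4)$ at the new prices. If the new output were $1-b$, side $1$ would hold it with budgets $(\eta,\eta)$, by Lemma 9. This would give an attack with $r=\eta/4$, contradicting quietness. The claim follows.

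The table therefore changes at most $1+2m/\eta=O(m^5)=\mathrm{poly}(n)$ times. Hence $L\in\mathcal D$, completing the proof of Theorem C. ∎

## 8. Consequences

**Both conjectured bounds for plain complexity fail.** Theorem C refutes the EXPSPACE bound conjectured in [4]. For the PSPACE bound, choose a decidable $W$ so hard that $\{1^{2^{2^j}}:j\in W\}\notin\mathrm{PSPACE}$. For any plain $U$, Lemma 8 decides $j\in W$ using queries of length $\mathrm{poly}(j)$, which is at most $2^j$ for large $j$. On input $1^{2^{2^j}}$, all strings of length at most $2^j$ can be queried in advance. So this decidable language lies in $\mathrm P_{tt}^{R_U}$ for every plain $U$. We do not determine the nonadaptive plain class exactly.

**The halting problem.** The c.e. set $E$ is not in $\mathcal D$, since otherwise the first random string of length $n$ would have complexity $O(\log n)$. Since $E$ reduces to the halting problem in polynomial time, Theorem C recovers Milovanov's result [16] that the halting problem is outside $\mathrm P^{R_U}$ for some plain $U$.

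**Feasible axiomatic power.** Let $\mathrm{Diag}(U)$ consist of all true sentences "$z\in R_U$" and "$z\notin R_U$", with strings written as binary numerals. Call an arithmetical formula $\lambda(x)$ *feasible over $U$* if there is a single true sentence $\theta$ such that every true instance $\lambda(\bar x)$ has a proof of $\mathrm{poly}(|x|)$ symbols from $\mathsf{PA}+\theta+\mathrm{Diag}(U)$.

**Corollary 11.** A formula is feasible over every optimal prefix-free machine if and only if it defines a set in EXPSPACE. It is feasible over every optimal plain machine if and only if it defines a set in $\mathcal D$.

*Proof.* It suffices to show that $\lambda$ is feasible over $U$ exactly when the set $L$ it defines lies in $\mathrm P^{R_U}$.

If $\lambda$ is feasible, guess a proof and check its extra axioms with the oracle. All axioms are true, so $L\in\mathrm{NP}^{R_U}=\mathrm P^{R_U}$.

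Conversely, let a polynomial-time machine $M$ decide $L$ with oracle $R_U$. Let $\theta$ say that $\lambda(x)$ holds whenever $M$ has an accepting transcript on $x$ whose oracle answers are all correct. True instances of polynomial-time predicates, suitably formalized, have polynomial-size proofs in $\mathsf{PA}$ [18]. For $x\in L$, we can thus verify the actual transcript and its list of queries with a short proof. Each answer is an axiom of $\mathrm{Diag}(U)$, so $\theta$ yields $\lambda(\bar x)$. ∎
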